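\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\PR}{\mathop{\mathbf{Pr}}}
\newcommand{\Var}{\mathop{\mathbf{Var}}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\Cape}{\mathit{Cape}}
\newcommand{\R}{\mathcal R}
\newcommand{\RIIe}{\mathcal R^{\parallel,ent}}
\newcommand{\QIIe}{\mathcal Q^{\parallel,ent}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}

\title{Entangled simultaneity versus almost linear\\ classical communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
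In 2016 Gavinsky gave a partial function on $n$-bit inputs that can be computed with $O(\log^2n)$ entangled qubits sent simultaneously to a referee, but requires $\Omega(\sqrt n)$ bits of classical two-way communication.

We raise the exponent of the lower bound from $1/2$ to $1$. Our partial function $\Cape$ has an entangled simultaneous protocol of cost $O(\log^2n)$, in which the messages are classical, and its classical two-way complexity is at least $n/2^{O((\log\log n)^3)}$. Variants of it give $O(\log n)$ versus $n^{1-\eps}$ for every fixed $\eps>0$, and $2^{O((\log\log n)^3)}$ versus $\Omega(n)$. The same separations hold between quantum one-way and classical two-way communication.
\end{abstract}

\section{Introduction}

An exponential separation between quantum and classical communication can be strengthened by restricting the quantum protocol further, or by bringing the classical lower bound closer to the input length $n$. This paper asks how far one can go in both directions at once for Boolean functions. The main earlier results are as follows. Unless stated otherwise, they concern partial functions, the quantum cost is poly-logarithmic, and the lower bound is for randomised two-way protocols.
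\begin{itemize}
\item Raz~\cite{Raz99} obtained an exponential separation with a \emph{two-way} quantum protocol, and Klartag and Regev~\cite{KR11} obtained one with a \emph{one-way} protocol. The classical complexity of their Vector in Subspace Problem is now known to be the square root of the dimension~\cite{Wang26}, which is less than the square root of the input length.
\item Gavinsky~\cite{Gav16} showed that \emph{entangled simultaneous messages} suffice. His function $\mathit{Shape}$ costs $O(\log^2n)$ qubits in that model and $\Omega(\sqrt n)$ bits classically.
\item Later separations for this model have additional features: time-efficient players, with lower bounds $\tilde\Omega(n^{1/4})$~\cite{GRT21} and $\tilde\Omega(n^{1/3})$~\cite{GSTW23}; logarithmic cost~\cite{AGL23}; and classical messages~\cite{GMPY}. None has a larger exponent than~\cite{Gav16}.
\item Lower bounds of $n^{1-\eps}$ follow from the query separations of~\cite{BS21,SSW21} by lifting~\cite{CFKMP21}. The quantum protocols there are \emph{interactive}, and use more rounds as $\eps$ decreases. The recent exponential separations for total functions~\cite{Gav26,LG26} also use quantum interaction.
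\item For \emph{relations}, a linear lower bound is compatible with a logarithmic one-way quantum protocol~\cite{ADGG26}.
\end{itemize}
We know of no earlier function that has a poly-logarithmic one-way or simultaneous quantum protocol and classical complexity $n^{1/2+\Omega(1)}$. We show that the classical complexity of such a function can be almost linear. Write $\R$ for randomised two-way complexity, and $\RIIe$ for the complexity of simultaneous message passing with classical messages and entangled players.

\begin{theorem}\label{t_main}
Each of the following holds, for infinitely many $n$, for some partial function $f:\pmo^n\times\pmo^n\to\{0,1\}$.
\begin{enumerate}
\item[(i)] $\RIIe(f)=O(\log^2n)$ and $\R(f)\ge n/2^{O((\log\log n)^3)}$.
\item[(ii)] $\RIIe(f)=O(\eps^{-1}\log n)$ and $\R(f)\ge n^{1-\eps}$, for any fixed $\eps\in(0,1)$.
\item[(iii)] $\RIIe(f)\le2^{O((\log\log n)^3)}$ and $\R(f)=\Omega(n)$.
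\end{enumerate}
In each case the upper bound also bounds the number of shared EPR pairs, and the cost of a quantum one-way protocol without entanglement.
\end{theorem}

Part (i) has the same cost and the same amount of entanglement as the protocol of~\cite{Gav16}, in a weaker model, and its lower bound has the best possible exponent. In part (ii) the quantum cost has the best possible order, since an entangled protocol of cost $c$ can be simulated with $2^{O(c)}$ classical bits~\cite{SZ08}. In part (iii) the classical bound has the best possible order. We do not obtain a poly-logarithmic protocol and a linear lower bound for the same function.

Section~\ref{s_com} defines the problem and explains the approach. Sections~\ref{s_qua}--\ref{s_code} prove parts (i) and (ii), and Section~\ref{s_lin} proves part (iii).

\section{Preliminaries}\label{s_prelim}

Bits take the values $\pm1$, and strings are multiplied coordinate-wise. Logarithms and entropies are binary, except for $\ln$.

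Let $I$ be a finite set. For $\alpha\subseteq I$ put $\chi_\alpha(x)=\prod_{i\in\alpha}x_i$. A function $\psi$ from $\pmo^I$ to a Euclidean space has an expansion $\psi=\sum_\alpha\hat\psi(\alpha)\chi_\alpha$. Its \emph{degree} is the largest $|\alpha|$ with $\hat\psi(\alpha)\ne0$. We write $|\psi|$ for the pointwise Euclidean norm. Norms $\|\cdot\|_p$, inner products of functions and unspecified expectations refer to the uniform distribution. A \emph{density} is a non-negative function with mean $1$. A \emph{$k$-square} is a function $|\psi|^2$ where $\psi$ has degree at most $k$; equivalently, it is a sum of squares of polynomials of degree at most $k$.

For $J\subseteq I$, the operator $\sigma_J$ flips the coordinates in $J$ of a function's argument. The \emph{noise operator} is $T_\tau f(x)=\E_\nu f(x\nu)$, where the bits $\nu_i$ are independent with mean $e^{-\tau}$. It multiplies $\chi_\alpha$ by $e^{-\tau|\alpha|}$. We use Poincar\'e's and Bonami's inequalities (see~\cite{OD14}):
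\begin{equation}\label{e_poin}
\Var r\le\tfrac14\sum_{i\in I}\E(r-\sigma_ir)^2,\qquad\quad
\E r^4\le9^{\deg r}\,(\E r^2)^2 .
\end{equation}

A multiset in $\F_2^d$ is \emph{$\lambda$-biased} if the average over it of every non-trivial character has absolute value at most $\lambda$.

\begin{fact}[\cite{AGHP92}]\label{f_bias}
For all $d$ and $\lambda\in(0,1)$ there is a $\lambda$-biased multiset in $\F_2^d$ whose size is a power of two and is $O(d^2/\lambda^2)$.
\end{fact}

Let $v$ be uniform in a $\lambda$-biased multiset in $G=\F_2^d$. For every subspace $P$ and every real function $\varphi$ on $G/P$, Fourier expansion gives
\begin{equation}\label{e_mix}
\E_v\sum_{z}\varphi(z)\varphi(z+v)\le\frac{\big(\sum_z\varphi(z)\big)^2}{|G/P|}+\lambda\sum_z\varphi(z)^2 .
\end{equation}

Subsets of a set are added modulo $2$. For $A\subseteq G$ and a subspace $K$, the \emph{shadow} $A/K\subseteq G/K$ is the set of cosets that contain an odd number of elements of $A$. Shadows of subsets of $G/K$ modulo $K'\supseteq K$ are defined in the same way. Taking a shadow is linear, does not increase size, and satisfies $(A/K)/K'=A/K'$.

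\section{Communication complexity}\label{s_com}

We follow the conventions of~\cite{KN97}. Protocols may err with probability $1/3$ on each input where the function is defined. In $\R$ the players have shared randomness. In $\RIIe$ they share an input-independent quantum state, and each sends one classical message to a referee, who announces the answer. The referee shares no entanglement with them. This is a restriction of the model $\QIIe$ of~\cite{Gav16}, where the messages are quantum.

Throughout, $m$ is a sufficiently large integer and $q$ is a power of two with $64\le q\le2^m$. Asymptotic notation refers to $m\to\infty$, uniformly in $q$. Let $d$ be the least multiple of $\log q$ that is at least $5m$, so $d<6m$. Put $G=\F_2^d$ and $N=2^d$. We also regard $G$ as a vector space over $\F_q$.

The inputs will be short descriptions of functions on $G$. They come from the following lemma, which is proved in Section~\ref{s_code}. Given a family $\mathcal K$ of subspaces of $G$, write
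\[
\Omega=\{(K,u):K\in\mathcal K,\ u\in G/K\},\qquad
\partial A=\{(K,u):K\in\mathcal K,\ u\in A/K\}\quad(A\subseteq G).
\]

\begin{lemma}\label{l_code}
There is a family $\mathcal K$ of $w\le2^{O(\log^3m)}$ subspaces of $G$, each of codimension less than $m+64$, with the following properties.
\begin{enumerate}
\item[(a)] If $0<|A|\le2^m$, then $\partial A\ne\emptyset$.
\item[(b)] If $|\partial X|\le2^m/(4d^{10})$, then $\partial X=\partial A$ for some $A$ with $|A|\le d^{10}|\partial X|$.
\end{enumerate}
\end{lemma}

A string $z\in\pmo^\Omega$ consists of one table for each $K\in\mathcal K$. Its \emph{encoding} is
\[
\bar z(h)=\prod_{K\in\mathcal K}z(K,h+K)\qquad(h\in G).
\]
The map $z\mapsto\bar z$ is a homomorphism, and its image, the \emph{code}, is closed under translations of $G$. Since
\begin{equation}\label{e_char}
\chi_A(\bar z)=\chi_{\partial A}(z),
\end{equation}
property (a) says that any $2^m$ bits of a uniform codeword are independent and uniform. In particular $|\Omega|\ge2^m$.

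An input consists of $q$ such strings, called \emph{rows}. Put $I=\F_q\times\Omega$ and $V=\F_q\times G$. For $x\in\pmo^I$, let $\bar x\in\pmo^V$ be its row-by-row encoding. We apply $\partial$ to subsets of $V$ row by row, so~\eqref{e_char} still holds. The input length $n=|I|$ satisfies
\begin{equation}\label{e_n}
2^m\le n\le q\cdot2^{m+O(\log^3m)} .
\end{equation}

For $s\in G$ let $L_s=\{(a,as):a\in\F_q\}\subseteq V$. Its cosets are the \emph{$s$-lines}. Each of them contains one point of every row, and two distinct points lie on a common $s$-line for at most one $s$. For $Z\in\pmo^V$ put
\[
\Lambda_s(Z)=\E_{p\in V,\ l\in L_s}Z(p)Z(p+l).
\]

\begin{definition}[$\Cape$: \emph{C}oded \emph{A}pproximate \emph{Pe}riodicity]
Alice holds $x\in\pmo^I$ and Bob holds $y\in\pmo^I$. The function is
\[
\Cape(x,y)=\begin{cases}
1&\text{if }\Lambda_s(\bar x\bar y)\ge9/10\text{ for some }s\in G;\\
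0&\text{if }\Lambda_s(\bar x\bar y)\le2/q\text{ for all }s\in G;\\
\text{undefined}&\text{otherwise.}
\end{cases}
\]
\end{definition}

So the players must decide whether the rows of $\bar x\bar y$ are, approximately, the shifts of one function by the multiples of a hidden vector $s$.

\subsection{Intuition behind $\Cape$ and its analysis}

Without the encoding, $\Cape$ is a distributed and noisy form of Simon's problem~\cite{Sim97}, and a close relative of $\mathit{Shape}$. Its quantum cost is poly-logarithmic in $N$. Its classical cost is polynomial in $N$, but by the birthday paradox it is at most about the square root of the input length. We therefore make the table far longer than the input, with $N\ge2^{5m}$, and restrict it to a code of dimension about $2^m$. The code is translation-invariant, so periodic instances remain and the quantum protocol is unaffected.

Since the code is $2^m$-wise independent, polynomials of degree $2^m$ in the encoded bits do not notice the restriction. The players, however, may also look at the short tables themselves. Property (b) deals with this. It says that a parity of few table entries, if it depends only on the encoding, is a parity of few encoded bits. Parities of many table entries are suppressed by noise, whose use here follows~\cite{Gav16}. In other words, the code gives a derandomised noisy hypercube in the sense of~\cite{BGH12,GVZ14}. We need one that is translation-invariant and whose independence is almost equal to its dimension.

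It is not enough to approximate a protocol by a low-degree polynomial, because low-degree polynomials do detect periodicity. We must also use the non-negativity of a rectangle, and a polynomial that is non-negative on the code can be negative elsewhere. So we show that each side of a large rectangle, after noise, dominates a function that is exponentially close to a low-degree \emph{sum of squares}. A sum of squares stays non-negative on the full cube $\pmo^V$, and there a birthday-type estimate completes the proof.

Several ingredients have precedents. Multiplying table look-ups along an expander is Siegel's method of obtaining high independence~\cite{Sie04}. Combining bounded independence with noise is the theme of~\cite{HLV18}. Lee, Raghavendra and Steurer~\cite{LRS15} approximate high-entropy densities by low-degree squares with respect to low-degree tests. The expansion of a noisy square in Lemma~\ref{l_sos}, together with truncation by binomial tails, also appears in recent work on semidefinite formulations~\cite[Section~7.2]{BI26}. The ideas behind Lemma~\ref{l_code} are credited in Section~\ref{s_code}.

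\section{Solving $\Cape$ with simultaneous entangled messages}\label{s_qua}

Identify $V$ with $\F_2^{d+\log q}$, and write $Z=\bar x\bar y$ and $\hat Z(\xi)=\E_pZ(p)(-1)^{\xi\cdot p}$.

\paragraph{Protocol for one sample.}
The players share the state $|V|^{-1/2}\sum_p|p\rangle|p\rangle$. Alice applies the phases $\bar x(p)$ and Bob applies the phases $\bar y(p)$. Each then applies the Hadamard transform, measures, and sends the outcome to the referee. The pair of outcomes $(\xi_A,\xi_B)$ has amplitude $|V|^{-1/2}\hat Z(\xi_A+\xi_B)$. Hence the referee obtains $\xi=\xi_A+\xi_B$ with probability $\hat Z(\xi)^2$, and for every $s$
\[
\PR[\xi\perp L_s]=\sum_{\xi\perp L_s}\hat Z(\xi)^2=\Lambda_s(Z).
\]

\paragraph{Protocol for $\Cape$.}
The players produce $M=4d/\log q+4$ independent samples. The referee answers $1$ if, for some $s$, at least half of the samples are orthogonal to $L_s$.

If $\Lambda_s(Z)\ge9/10$ for some $s$, then by Markov's inequality the answer is $1$ with probability at least $4/5$. If $\Lambda_s(Z)\le2/q$ for all $s$, then the answer is $1$ with probability at most
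\[
N\cdot2^M(2/q)^{M/2}\le Nq^{-M/4}=1/q,
\]
where we used $q\ge64$. Each sample takes $d+\log q=O(m)$ EPR pairs and $O(m)$ bits. In the one-way model, Alice instead sends $|V|^{-1/2}\sum_p\bar x(p)|p\rangle$, and Bob applies his phases and takes the sample himself.

\begin{theorem}\label{t_up}
$\Cape$ has an $\RIIe$ protocol that uses $O(m^2/\log q)$ bits and EPR pairs, and a quantum one-way protocol of the same cost without entanglement.
\end{theorem}

\section{Solving $\Cape$ with classical interaction}\label{s_cla}

\begin{theorem}\label{t_low}
$\R(\Cape)\ge2^{m-O(\log^3m)}$.
\end{theorem}

In view of~\eqref{e_n}, Theorems~\ref{t_up} and~\ref{t_low} give part (i) of Theorem~\ref{t_main} when $q=64$, and part (ii) when $q=2^{\lfloor\eps m\rfloor}$.

Fix the parameters
\[
\tau=\frac1{4000w},\qquad\Delta=\Big\lfloor\frac{\tau^32^m}{m^{13}}\Big\rfloor\ge2^{m-O(\log^3m)} .
\]

\begin{definition}[The distributions $\mu_0$ and $\mu_1$]
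For $s\in G$, let $W_s$ be the group of all $z\in\pmo^I$ such that $\bar z$ is constant on every $s$-line.
\begin{itemize}
\item Under $\mu_0$, the inputs $x$ and $y$ are independent and uniform.
\item Under $\mu_1$, choose $s\in G$, $x\in\pmo^I$ and $z\in W_s$ uniformly, choose independent bits $\nu_i$ with mean $e^{-2\tau}$, and put $y=xz\nu$.
\end{itemize}
\end{definition}

These distributions mostly respect the promise:
\begin{equation}\label{e_prom}
\PR_{\mu_0}[\Cape=0]\ge1-324/N,\qquad\PR_{\mu_1}[\Cape=1]\ge0.99 .
\end{equation}
Under $\mu_0$, the string $Z=\bar x\bar y$ is $8$-wise independent, and $\Lambda_s(Z)-1/q$ is a homogeneous quadratic with variance at most $2/(q^2N)$. By~\eqref{e_poin} its fourth moment is at most $324/(q^4N^2)$. So $\Lambda_s(Z)>2/q$ with probability at most $324/N^2$, and we take a union bound over $s$. Under $\mu_1$ we have $\Lambda_s(\bar x\bar y)=\Lambda_s(\bar\nu)\le1$. The mean of this quantity is at least $e^{-4\tau w}\ge0.999$, and Markov's inequality applies.

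\subsection*{Proof outline}

We show that every large rectangle is almost as heavy under $\mu_1$ as under $\mu_0$.
\begin{itemize}
\item Step 1 finds a low-degree square, up to an exponentially small error, under every noisy density of high min-entropy.
\item Step 2 shows that on the full cube $\pmo^V$, a low-degree square becomes almost constant when it is averaged over $s$-periodic strings, for most $s$.
\item Step 3 connects these two facts through Lemma~\ref{l_code}.
\item Step 4 applies the corruption bound.
\end{itemize}

\subsection*{Step 1}

The square root of a noisy density has most of its Fourier weight at low degree. Further noise allows us to discard a small non-negative part, after which the remaining high-degree weight is exponentially small.

\begin{lemma}\label{l_sos}
Let $f\le2^\Delta$ be a density on $\pmo^I$ that is invariant under multiplication by a subgroup $W$. Let $k\ge400\Delta/\tau^2$ be an integer. Then there are a real function $u$ and a $W$-invariant vector-valued function $\psi$ of degree at most $k$ such that
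\[
0\le u\le T_\tau f,\qquad\E u\ge0.99,\qquad\E|\psi|^2\le1,\qquad\big\|u-|\psi|^2\big\|_1\le2e^{-k\tau/32}.
\]
\end{lemma}

\begin{proof}
For $t>0$ put $F_t=T_tf$. This function is positive, and $\frac d{dt}F_t=\frac12\sum_i(\sigma_iF_t-F_t)$. The inequality $(a-b)(\ln a-\ln b)\ge4(\sqrt a-\sqrt b)^2$ gives
\[
-\frac d{dt}\E[F_t\ln F_t]=\frac14\sum_i\E\big[(F_t-\sigma_iF_t)(\ln F_t-\ln\sigma_iF_t)\big]
\ge4\sum_\alpha|\alpha|\,\widehat{\sqrt{F_t}}(\alpha)^2 .
\]
Since $0\le\E[F_t\ln F_t]\le\Delta\ln2$, there is $t\in(0,\tau/2]$ such that $\varphi=\sqrt{F_t}$ satisfies
\begin{equation}\label{e_fisher}
\sum_\alpha\hat\varphi(\alpha)^2=1,\qquad\sum_\alpha|\alpha|\,\hat\varphi(\alpha)^2\le\Delta/\tau .
\end{equation}

Let $\rho=e^{-(\tau-t)}$ and $\zeta=1-\rho^2\ge1-e^{-\tau}\ge\tau/2$. Write independent bits of mean $\rho$ as $\nu_i=\rho+\sqrt\zeta\,\omega_i$. The products $\prod_{i\in\beta}\omega_i$ are orthonormal, and
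\[
\varphi(x\nu)=\sum_\beta\Psi_\beta(x)\prod_{i\in\beta}\omega_i,\qquad\text{where}\quad
\Psi_\beta=\sum_{\alpha\supseteq\beta}\hat\varphi(\alpha)\,\rho^{|\alpha|-|\beta|}\zeta^{|\beta|/2}\chi_\alpha .
\]
Hence $T_\tau f(x)=\E_\nu\varphi(x\nu)^2=\sum_\beta\Psi_\beta(x)^2$.

The numbers $\hat\Psi_\beta(\alpha)^2$ form a probability distribution on pairs $(\alpha,\beta)$. Under it, $\alpha$ is drawn with probability $\hat\varphi(\alpha)^2$, and $\beta$ retains each element of $\alpha$ independently with probability $\zeta$. Put $b=100\Delta/\tau$, and define
\[
\Psi=(\Psi_\beta)_{|\beta|\le b},\qquad u=|\Psi|^2 .
\]
Then $0\le u\le T_\tau f$, and~\eqref{e_fisher} gives $\E u=\PR[|\beta|\le b]\ge\PR[|\alpha|\le b]\ge0.99$.

Let $\psi$ be the part of $\Psi$ of degree at most $k$. Its Fourier support lies in that of $\varphi$, so it is $W$-invariant. Also $\|\psi\|_2\le\|\Psi\|_2\le1$. Since $k\zeta\ge2b$, the Chernoff bound gives
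\[
\|\Psi-\psi\|_2^2=\PR\big[|\alpha|>k,\ |\beta|\le b\big]\le e^{-k\zeta/8}\le e^{-k\tau/16}.
\]
Finally, $\|u-|\psi|^2\|_1\le\|\Psi-\psi\|_2\,(\|\Psi\|_2+\|\psi\|_2)$.
\end{proof}

\subsection*{Step 2}

This step takes place on the full cube $\pmo^V$ and does not involve the code. Let $P_sU(Z)=\E_{Z'}U(ZZ')$, where $Z'$ is uniform among all strings that are constant on every $s$-line. The operator $P_s$ is an orthogonal projection.

\begin{lemma}\label{l_cube}
Let $U$ be a $k$-square on $\pmo^V$ with $\E U\le1$, where $k\ge1$ and $N\ge qk^4$. Then
\[
\E_s\|P_sU-\E U\|_1=O(k^{-1/3}).
\]
\end{lemma}

\begin{proof}
Let $U=|\psi|^2$. We first add a little mass, in order to bound the gradient pointwise. Put $\eta=k^{-4/3}$ and
\[
\nabla_\beta\psi=\sum_{\alpha\supseteq\beta}\hat\psi(\alpha)\chi_{\alpha\setminus\beta},\qquad
\phi=\big(\eta^{|\beta|/2}\nabla_\beta\psi\big)_{\beta\subseteq V},\qquad\tilde U=|\phi|^2 .
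\]
Then $\phi$ has degree at most $k$, $\tilde U\ge U$, and $\E\tilde U\le(1+\eta)^k\E U$. So $\|\tilde U-U\|_1=O(k^{-1/3})$ and $\E\tilde U=O(1)$, and it suffices to prove the bound for $\tilde U$.

For $p\in V$ let $D_p=\sigma_p\phi-\phi$. Then $|D_p|^2=4\sum_{\beta\ni p}\eta^{|\beta|-1}|\nabla_\beta\psi|^2$, and $\nabla_\beta\psi=0$ when $|\beta|>k$. Therefore
\[
\sum_p|D_p|^2\le\frac{4k}\eta|\phi|^2\quad\text{at every point.}
\]
Put $\theta_p=|D_p|/(|\phi|+|\sigma_p\phi|)$, with $0/0=0$. The last display and Parseval's identity give
\begin{equation}\label{e_theta}
\theta_p\le1,\qquad\sum_p\theta_p^2\le\frac{4k}\eta,\qquad\sum_p\E|D_p|^2\le4k\E\tilde U .
\end{equation}

Fix $s$ and let $F=P_s\tilde U$. For a point $p$, let $J=J(p,s)$ consist of the other $q-1$ points of its $s$-line. Flipping a whole line does not change $F$, so
\[
2F=P_s(\tilde U+\sigma_p\sigma_J\tilde U),\qquad2\sigma_pF=P_s(\sigma_p\tilde U+\sigma_J\tilde U).
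\]
The function $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is jointly convex. Jensen's inequality and~\eqref{e_poin} therefore give
\begin{equation}\label{e_var}
\Var\sqrt F\le\frac18\sum_p\E\delta_p^2,\qquad\text{where}\quad
\delta_p=\sqrt{|\phi|^2+|\sigma_p\sigma_J\phi|^2}-\sqrt{|\sigma_p\phi|^2+|\sigma_J\phi|^2}.
\end{equation}

We claim that $\delta_p$ is of second order. Write $D_J=\sigma_J\phi-\phi$, and define the remainders
\[
R_p=(\sigma_p-1)(\sigma_J-1)\phi,\qquad R'_p=D_J-\sum_{p'\in J}D_{p'} .
\]
Replacing $\sigma_p\sigma_J\phi$ by $\phi+D_p+D_J$ changes $\delta_p$ by at most $|R_p|$. After this replacement, the expressions under the two square roots differ by exactly $2\langle D_p,D_J\rangle$, and the sum of the two roots is at least $|\phi|+|\sigma_p\phi|$. Consequently
\[
|\delta_p|\le|R_p|+2\theta_p|D_J|\le|R_p|+2|R'_p|+2\theta_p\sum_{p'\in J}|D_{p'}| ,
\]
and so
\begin{equation}\label{e_delta}
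\delta_p^2\le3|R_p|^2+12|R'_p|^2+12q\,\theta_p^2\sum_{p'\in J}|D_{p'}|^2 .
\end{equation}

Let $c_s(\alpha)$ be the number of ordered pairs of distinct points of $\alpha$ that lie on a common $s$-line. If $|\alpha|\le k$, then $\E_sc_s(\alpha)\le k^2/N$. Put $j=|\alpha\cap J|$.
\begin{itemize}
\item In $R_p$, the coefficient $\hat\phi(\alpha)$ is multiplied by a number of absolute value at most $4$, which is zero unless $p\in\alpha$ and $j\ge1$. The squares of these multipliers, summed over $p$, total at most $16c_s(\alpha)$.
\item In $R'_p$, the multiplier is $(-1)^j-1+2j$, whose square is at most $8j(j-1)$. Summed over $p$, this is at most $8q\,c_s(\alpha)$.
\item The functions $\theta_p$ and $D_{p'}$ do not depend on $s$, and $\PR_s[p'\in J(p,s)]\le1/N$.
\end{itemize}
Sum~\eqref{e_delta} over $p$ and average over $s$. Using~\eqref{e_theta} and~\eqref{e_var}, we obtain
\[
\E_s\Var\sqrt F=O\Big(\frac{qk^2}{\eta N}\Big)=O(k^{-2/3}).
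\]
To finish, let $r=\E\sqrt F$. Then $\E F-r^2=\Var\sqrt F$, and the Cauchy--Schwarz inequality gives $\|F-r^2\|_1\le2(\E F\cdot\Var\sqrt F)^{1/2}$. Average over $s$ and use Jensen's inequality.
\end{proof}

\subsection*{Step 3}

We now move the squares of Step 1 from the code to the full cube.

\begin{lemma}\label{l_rect}
If $f,g\le2^\Delta$ are densities on $\pmo^I$, then $\E_{\mu_1}f(x)g(y)\ge9/10$.
\end{lemma}

\begin{proof}
Let $Q_s$ be the operator that averages over multiplication by $W_s$. Then
\[
\E_{\mu_1}f(x)g(y)=\E_s\langle T_\tau f,Q_sT_\tau g\rangle .
\]
Every $W_s$ contains the kernel $W=\{z:\bar z\equiv1\}$ of the encoding. Averaging $f$ and $g$ over $W$ does not change the right-hand side, so we may assume that both are $W$-invariant. Put
\[
k_1=\lceil400\Delta/\tau^2\rceil,\qquad k_2=\lceil64k_1\ln(n+1)/\tau\rceil .
\]
Then $k_1\le k_2=O(\Delta m/\tau^3)=O(2^m/m^{12})$. Hence $k_2\le2^m/(4d^{10})$ for large $m$.

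Apply Lemma~\ref{l_sos} to $f$ with $k=k_1$, and to $g$ with $k=k_2$. Call the results $u_1,\psi_1$ and $u_2,\psi_2$, and write $u_j'=|\psi_j|^2$. We have $\|u_2\|_\infty\le2^\Delta$. The function $\psi_1$ has at most $(n+1)^{k_1}$ non-zero Fourier coefficients, so $\|u_1'\|_\infty\le(n+1)^{k_1}$. For every $s$, therefore,
\begin{align*}
\langle T_\tau f,Q_sT_\tau g\rangle\ge\langle u_1,Q_su_2\rangle
&\ge\langle u_1',Q_su_2'\rangle-\|u_1-u_1'\|_1\|u_2\|_\infty-\|u_1'\|_\infty\|u_2-u_2'\|_1\\
&\ge\langle u_1',Q_su_2'\rangle-2e^{-12\Delta}2^\Delta-2(n+1)^{-k_1}.
\end{align*}
Both error terms are $o(1)$.

By~\eqref{e_char}, the characters that are trivial on $W$ are exactly the $\chi_{\partial X}$ with $X\subseteq V$. So every $\alpha$ in the Fourier support of $\psi_j$ has the form $\partial X$, and has size at most $k_2$. Lemma~\ref{l_code}(b), applied to each row, gives $\alpha=\partial A$ with $|A|\le d^{10}k_2\le2^m/4$. Replacing each $\chi_\alpha(x)$ by $\chi_A(\bar x)$, we obtain
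\[
u_j'(x)=U_j(\bar x),\qquad\text{where $U_j$ is a $(2^m/4)$-square on all of $\pmo^V$.}
\]

The string $\bar x$ is $2^m$-wise independent, so $\E U_j=\E u_j'\in[0.99-o(1),1]$. For uniform $z\in W_s$ we have $\bar z(a,h+as)=Z_0(h)$, where $Z_0$ is row $0$ of $\bar z$. The homomorphism $z\mapsto Z_0$ maps $W_s$ onto the code, because the code is translation-invariant. Thus $Z_0$ is a uniform codeword, and is $2^m$-wise independent as well.

The product $U_1(\bar x)U_2(\bar x\bar z)$ has degree at most $2^m$ in each of the independent strings $\bar x$ and $Z_0$. Its expectation is therefore unchanged when both are replaced by uniform strings:
\[
\langle u_1',Q_su_2'\rangle=\langle U_1,P_sU_2\rangle=\langle P_sU_1,P_sU_2\rangle .
\]
Since $N\ge2^{5m}\ge q2^{4m}$, Lemma~\ref{l_cube} applies with $k=2^m$. It gives $\E_s\|P_sU_j-1\|_1\le0.01+o(1)$. Any non-negative numbers $a,b$ satisfy $ab\ge1-|a-1|-|b-1|$. Hence $\E_s\langle P_sU_1,P_sU_2\rangle\ge0.98-o(1)$.
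\end{proof}

\subsection*{Step 4}

We use the standard corruption argument in the following form.

\begin{claim}\label{c_cor}
Let $F$ be a partial function, and let $\nu_0,\nu_1$ be distributions with $\PR_{\nu_j}[F=j]\ge0.99$ for $j=0,1$. Suppose that $D\ge4$ and that $\nu_1(R)\ge\nu_0(R)/10$ for every rectangle $R$ with $\nu_0(R)\ge2^{-D}$. Then $\R(F)=\Omega(D)$.
\end{claim}

\begin{proof}
Reduce the error to $0.005$ and fix the randomness. This gives a deterministic protocol of cost $c=O(\R(F))$ with $\PR_{\nu_0}[\text{output }1]+\PR_{\nu_1}[\text{output }0]\le0.03$. Suppose that $c\le D-2$. Then its rectangles of $\nu_0$-measure below $2^{-D}$ have total measure at most $1/4$. So $\PR_{\nu_1}[\text{output }0]\ge(0.97-0.25)/10>0.03$, a contradiction.
\end{proof}

If $\mu_0(A\times B)\ge2^{-\Delta}$, then the densities of the uniform distributions on $A$ and on $B$ are at most $2^\Delta$. Lemma~\ref{l_rect} gives $\mu_1(A\times B)\ge0.9\,\mu_0(A\times B)$. By~\eqref{e_prom} and Claim~\ref{c_cor} we have $\R(\Cape)=\Omega(\Delta)$, which proves Theorem~\ref{t_low}.

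\section{Recovering a sparse set from its shadows}\label{s_code}

It remains to prove Lemma~\ref{l_code}. Define the \emph{gap} of a subspace $K\subseteq G$ as $\gamma(K)=\codim K-m$.

\subsection*{Proof outline}
\begin{itemize}
\item Step 1 constructs a small family of subspaces such that a sparse set has few collisions modulo a typical member.
\item Step 2 shows that pairwise consistent sparse sets in the corresponding quotients are the shadows of a single sparse set.
\item Step 3 applies this repeatedly. Each application changes the gap by a constant factor, so only $O(\log d)$ levels are needed.
\end{itemize}

\subsection*{Step 1}

We need a linear lossless condenser. It is built from the Nisan--Wigderson generator~\cite{NW94}, as in Trevisan's extractor~\cite{Tre01} with the weak designs of~\cite{RRV02}. A connection between this method and lossless condensing was established in~\cite{TUZ07}. We give a direct proof of the form that we need.

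\begin{lemma}\label{l_cond}
For each $8\le a\le d$ there is a multiset $\mathcal V_a$ of $2^{O(\log^2d)}$ tuples $v=(v_1,\dots,v_a)\in G^a$ with the following property. For every non-empty $S\subseteq G$ with $|S|\le2^{d-4a}$,
\[
\PR_{X\in S,\ v\in\mathcal V_a}\Big[X+\sum_ic_iv_i\in S\ \text{ for some non-zero }c\in\F_2^a\Big]\le\frac1{12}.
\]
\end{lemma}

\begin{proof}
Let $g:\{0,1\}^\ell\to G$ enumerate a $1/(24d)$-biased multiset, with $\ell=O(\log d)$. Choose sets $B_1,\dots,B_a\subseteq[\ell]\times[\ell]$, each containing one element of every row, such that
\[
\sum_{j<i}2^{|B_i\cap B_j|}\le3a\qquad\text{for all }i.
\]
They can be chosen one at a time, since for a random $B_i$ each term has mean $(1+1/\ell)^\ell<3$. For each seed $y\in\{0,1\}^{\ell\times\ell}$, put into $\mathcal V_a$ the tuple with $v_i=g(y|_{B_i})$.

Fix $y$. Let $X\in S$ and $c\in\F_2^a$ be uniform, and put $Y=X+\sum_ic_iv_i$. Given $Y$, the vector $c$ is uniform over a set that has at least two elements whenever the event in the lemma occurs. So the probability of that event is at most
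\[
H(c\mid Y)=\sum_iH(c_i\mid Y,c_{i+1},\dots,c_a).
\]

We bound the average of the $i$th term over $y$. Fix the bits of $y$ outside $B_i$. Let $P$ be the span of all the values that $v_1,\dots,v_{i-1}$ can still take, so $\dim P\le3a$. The coset $X+c_iv_i+P$ is determined by $Y,c_{i+1},\dots,c_a$. Let $\pi$ be the distribution of $X+P$ on $G/P$. The binary entropy function satisfies $h(t)\le2\sqrt{t(1-t)}$, so the $i$th term is at most
\[
H(c_i\mid X+c_iv_i+P)\le\sum_{z\in G/P}\sqrt{\pi(z)\pi(z+v_i)} .
\]
Now average over $y|_{B_i}$, and apply~\eqref{e_mix} to $\varphi=\sqrt\pi$. The support of $\pi$ has at most $|S|$ elements, so the result is at most
\[
\frac{|S|}{|G/P|}+\frac1{24d}\le2^{-a}+\frac1{24d}.
\]
The sum over $i$ is at most $a2^{-a}+1/24<1/12$.
\end{proof}

Let $\mathcal E_a$ be the multiset of spans of the tuples in $\mathcal V_a$. For a subspace $P$ and $u\in S\subseteq G/P$, say that $E\in\mathcal E_a$ \emph{isolates} $u$ in $S$ if $\dim(P+E)=\dim P+a$ and no other element of $S$ is congruent to $u$ modulo $P+E$. Applying Lemma~\ref{l_cond} to the union of the cosets in $S$ gives
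\begin{equation}\label{e_iso}
\PR_{u\in S,\ E\in\mathcal E_a}[E\text{ isolates }u\text{ in }S]\ge\frac{11}{12}\qquad\text{if }\gamma(P)\ge4a\text{ and }0<|S|\le2^m .
\end{equation}
If $E$ isolates some element of $S$, then $S/(P+E)\ne\emptyset$.

\subsection*{Step 2}

For a subspace $K$ with $\gamma(K)\ge64$, put $a(K)=\lfloor\gamma(K)/8\rfloor$. Then $a(K)\ge8$ and $a(K)\ge\gamma(K)/9$. Let $\mathcal E(K)$ be the multiset of those $E\in\mathcal E_{a(K)}$ for which $\dim(K+E)=\dim K+a(K)$.

When $P\supseteq K$, isolation implies that $E\in\mathcal E(K)$. So $\mathcal E(K)$ is non-empty, and for such $P$ and $a=a(K)$ the bound~\eqref{e_iso} also holds with $E$ uniform in $\mathcal E(K)$.

The next lemma is an agreement statement in the spirit of the plane-versus-plane test~\cite{RS97}. Its proof uses greedy decoding, as for expander codes~\cite{SS96}.

\begin{lemma}\label{l_glue}
Let $\gamma(K)\ge64$ and $r\le2^m/4$. Suppose that sets $\alpha_E\subseteq G/(K+E)$, for $E\in\mathcal E(K)$, each have size at most $r$ and are \emph{consistent}:
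\[
\alpha_E/(K+E+E')=\alpha_{E'}/(K+E+E')\qquad\text{for all }E,E'\in\mathcal E(K).
\]
Then some $A\subseteq G/K$ with $|A|\le3r$ satisfies $A/(K+E)=\alpha_E$ for all $E\in\mathcal E(K)$.
\end{lemma}

\begin{proof}
We work in $G/K$, and identify each $E$ with its image there. It suffices to prove the following assertion. \emph{If consistent sets of size at most $2^m$ are not all empty, then there is a point $h$ with $h+E\in\alpha_E$ for at least $2/3$ of all $E\in\mathcal E(K)$.}

Indeed, given such an $h$, add $\{h+E\}$ to every $\alpha_E$ modulo $2$. This preserves consistency, lowers the average size by at least $1/3$, and raises each size by at most $1$. After at most $3r$ repetitions all the sets are empty, and no size ever exceeds $4r\le2^m$. Let $A$ be the sum of the singletons $\{h\}$ that were used.

To prove the assertion, let $\alpha_{E_0}$ be a largest set, of size $t$. Choose $u\in\alpha_{E_0}$ and $E_1,E_2\in\mathcal E(K)$ uniformly and independently, and put $P=E_0+E_1+E_2$. Call the choice \emph{clean} if this sum is direct and $u$ is the only element of $\alpha_{E_0}$ in the coset $u+P$.

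By~\eqref{e_iso}, $E_1$ isolates $u$ in $\alpha_{E_0}$ with probability at least $11/12$. For fixed $E_1$, the isolated elements map injectively into $S'=\{u'+E_1:u'\in\alpha_{E_0}\}$. By~\eqref{e_iso} again, the expected number of elements of $S'$ that $E_2$ fails to isolate is at most $|S'|/12\le t/12$. Both applications are valid, because the relevant gaps are at least $6a(K)$. So the choice is clean with probability at least $5/6$.

Fix $E_1$ and $E_2$, and suppose that $t'$ elements $u$ give a clean choice. By consistency, each of the corresponding $t'$ cosets of $P$ contains an odd number of elements of $\alpha_{E_1}$. Since $|\alpha_{E_1}|\le t$, at most $(t-t')/2$ of these cosets contain more than one. The same is true of $\alpha_{E_2}$. Call a clean choice \emph{good} if $u+P$ contains exactly one element $u_1$ of $\alpha_{E_1}$ and exactly one element $u_2$ of $\alpha_{E_2}$. At least $2t'-t$ elements $u$ give a good choice, so a random choice is good with probability at least $2/3$.

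For a good choice, consistency inside $u+P$ shows that the cosets $u,u_1,u_2$ intersect pairwise. In coordinates given by $P=E_0\oplus E_1\oplus E_2$, they therefore have the form
\[
(*,h_1,h_2),\qquad(h_0,*,h_2),\qquad(h_0,h_1,*).
\]
So they have a common point $h$. Now $u_1$ is the only element of $\alpha_{E_1}$ that meets $u$, and $h$ is the only point of $u\cap u_1$. Hence $h$ depends only on $u$ and $E_1$. Fix $u$ and $E_1$ so that at least $2/3$ of all $E_2$ give a good choice. For each such $E_2$ we have $h+E_2=u_2\in\alpha_{E_2}$.
\end{proof}

\subsection*{Step 3}

A \emph{block} is the span of a run $v_i,v_{i+1},\dots,v_j$ of consecutive entries of a tuple in some $\mathcal V_a$, or the zero space. There are $2^{O(\log^2d)}$ blocks. A subspace $K$ is \emph{admissible} if there is a chain
\[
0=K_0\subseteq K_1\subseteq\dots\subseteq K_j=K,\qquad j\le20\ln d+2,
\]
in which each $K_i$ is the sum of $K_{i-1}$ and a block, and $\gamma(K_i)\le0.95^i\,d$. An admissible $K$ is a \emph{leaf} if $\gamma(K)<64$.

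Let $\mathcal K$ be the set of leaves. There are at most $2^{O(\log^3d)}$ of them, and each has codimension less than $m+64$. We will use the following closure property.
\begin{quote}
$(*)$\quad Let $K$ be admissible and not a leaf. Let $B,B'$ be blocks, with $\dim(K+B)=\dim K+a(K)$. Then $K+B$ and $K+B+B'$ are admissible.
\end{quote}
Indeed, a chain for $K$ has length $j\le20\ln d$, because $1\le0.95^j\,d$. It can be extended by two steps, because $\gamma(K+B)\le\frac89\gamma(K)\le0.95^2\gamma(K)$.

\begin{proof}[Proof of Lemma~\ref{l_code}(a)]
Start with $K=0$. If $K$ is not a leaf and $A/K\ne\emptyset$, then by~\eqref{e_iso} some $E\in\mathcal E(K)$ has $A/(K+E)\ne\emptyset$. The space $K+E$ is admissible by $(*)$. Continuing in this way, we reach a leaf on which the shadow of $A$ is non-empty.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_code}(b)]
Let $r=|\partial X|\le2^m/(4d^{10})$. By induction on the codimension, we construct a set $A_K\subseteq G/K$ for each admissible $K$, such that:
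\begin{enumerate}
\item[(1)] $A_K=X/K$ if $K$ is a leaf;
\item[(2)] $|A_K|\le r\max\{1,\gamma(K)\}^{10}$;
\item[(3)] $A_K/K'=A_{K'}$ whenever $K'$ is admissible and is the sum of $K$ and a block.
\end{enumerate}
For a leaf, (1) is the definition and (2) holds because $|X/K|\le r$. Property (3) holds because $K'$ is then a leaf too.

Now suppose that $K$ is not a leaf, and write $a=a(K)$. By $(*)$, the spaces $K+E$ and $K+E+E'$ are admissible for $E,E'\in\mathcal E(K)$. By the induction hypothesis, the sets $A_{K+E}$ and $A_{K+E'}$ both have the shadow $A_{K+E+E'}$, and each has size at most $r(8\gamma(K)/9)^{10}$. Lemma~\ref{l_glue} gives a set $A_K$ with
\begin{equation}\label{e_child}
A_K/(K+E)=A_{K+E}\qquad\text{for all }E\in\mathcal E(K).
\end{equation}
It satisfies (2), since $3(8/9)^{10}<1$. To prove (3), let $K'=K+B\ne K$ be admissible, where $B$ is a block.

\emph{Case 1: $\dim K'\le\dim K+a$.} Put $S=A_K/K'+A_{K'}$, so $|S|\le2rd^{10}\le2^m$. For $E\in\mathcal E(K)$, the space $K''=K+E+B=K'+E$ is admissible by $(*)$. By~\eqref{e_child} and the induction hypothesis for $K+E$ and for $K'$,
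\[
A_K/K''=A_{K+E}/K''=A_{K''}=A_{K'}/K''.
\]
Thus $S/(K'+E)=\emptyset$ for every $E\in\mathcal E(K)$. Since $\gamma(K')\ge7a$, the bound~\eqref{e_iso} forces $S=\emptyset$.

\emph{Case 2: $\dim K'>\dim K+a$.} Cut the run that spans $B$ into two parts, so that $B=B_1+B_2$ for blocks $B_1,B_2$ with $\dim(K+B_1)=\dim K+a$. The space $K+B_1$ is admissible by $(*)$, and Case 1 gives $A_K/(K+B_1)=A_{K+B_1}$. The induction hypothesis gives $A_{K+B_1}/K'=A_{K'}$. This completes the induction.

Take $A=A_0$, which has size at most $d^{10}r$. For any leaf $K$, applying (3) along a chain for $K$ gives $A/K=A_K=X/K$. Hence $\partial A=\partial X$.
\end{proof}

\section{A linear lower bound}\label{s_lin}

To prove part (iii) of Theorem~\ref{t_main}, we take the OR of several instances of $\Cape$. Independent instances would increase the input length as much as the lower bound, so we generate them by an expander walk, as in~\cite{AKS87}.

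Take $q=64$, let $n_0$ be the input length of $\Cape$, and put
\[
b=\max\{100,\lceil n_0/\Delta\rceil\}\le2^{O(\log^3m)} .
\]
By Fact~\ref{f_bias}, the group $\pmo^{n_0}$ has a $2^{-\Delta}$-biased multiset of size $2^{O(\Delta)}$. Alice's input is a walk $(x_1,\dots,x_b)$ in the corresponding Cayley graph, given by its starting point and its steps. Bob's input is a walk $(y_1,\dots,y_b)$. The input length is $n=n_0+O(b\Delta)=O(b\Delta)$. Define $F=1$ if $\Cape(x_i,y_i)=1$ for some $i$, and $F=0$ if $\Cape(x_i,y_i)=0$ for all $i$.

Running the protocol of Section~\ref{s_qua} on each instance $O(\log b)$ times computes $F$ at cost $2^{O(\log^3m)}$. This is $2^{O((\log\log n)^3)}$, because $n\ge2^m$. The following theorem therefore completes the proof of Theorem~\ref{t_main}.

\begin{theorem}
$\R(F)=\Omega(n)$.
\end{theorem}

\begin{proof}
Let $\nu_0$ be uniform on pairs of walks. Under $\nu_1$, choose $i\in[b]$ uniformly, draw $(x_i,y_i)$ from $\mu_1$, and choose each walk uniformly among those with the given $i$th vertex. By~\eqref{e_prom} and since $b=o(N)$, we have $\PR_{\nu_j}[F=j]\ge0.99$ for $j=0,1$.

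Let $\nu_0(A\times B)\ge2^{-b\Delta/60}$. Let $f_i$ and $g_i$ be the densities of the $i$th vertex of a uniform walk in $A$ and in $B$, respectively. Then
\[
\frac{\nu_1(A\times B)}{\nu_0(A\times B)}=\E_i\E_{\mu_1}f_i(x)g_i(y).
\]
The set $S_i=\{x:f_i(x)>2^{\Delta-1}\}$ has measure at most $2^{1-\Delta}$. Any positive power of the walk operator, multiplied on its two sides by the projections onto two such sets, has norm at most $2^{1-\Delta}+2^{-\Delta}$. Hence a uniform walk satisfies $x_i\in S_i$ at $j$ prescribed times with probability at most $(3\cdot2^{-\Delta})^{j-1}$. It does so at $b/20$ or more times with probability at most
\[
2^b(3\cdot2^{-\Delta})^{b/20-1}\le2^{-b\Delta/30}.
\]
Since $A$ has measure at least $2^{-b\Delta/60}$, a uniform walk in $A$ satisfies
\[
\E_i\PR[x_i\in S_i]\le1/20+2^{-b\Delta/60}\le1/16 .
\]
For at least $7/8$ of the indices $i$, therefore, $\PR[x_i\in S_i]\le1/2$. For these $i$, removing $S_i$ and renormalising gives a density $f_i'\le2^\Delta$ with $f_i\ge f_i'/2$. The same holds for the $g_i$. By Lemma~\ref{l_rect},
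\[
\frac{\nu_1(A\times B)}{\nu_0(A\times B)}\ge\frac34\cdot\frac14\cdot\frac9{10}>\frac1{10}.
\]
Claim~\ref{c_cor} gives $\R(F)=\Omega(b\Delta)=\Omega(n)$.
\end{proof}

\section{Discussion}

A single round of entangled classical messages, of poly-logarithmic length, can replace $n^{1-o(1)}$ bits of classical interaction in computing a partial function. The following questions remain.
\begin{itemize}
\item Can one function have poly-logarithmic $\RIIe$-complexity and $\R$-complexity $\Omega(n)$? Our only super-poly-logarithmic loss is the number $w$ of subspaces in Lemma~\ref{l_code}. If $w$ could be made polynomial in $m$, then Section~\ref{s_lin} would give a positive answer.
\item Can logarithmic cost be combined with a lower bound of $n^{1-o(1)}$? Our parameters give cost $O(\log^2n/\log q)$ and lose a factor of $q$ in the lower bound.
\item The protocol uses entanglement between the players. Gavinsky's question~\cite{Gav16}, whether unentangled quantum simultaneous messages can be exponentially stronger than classical interaction for a partial function, is not settled by this work. For relations the answer is positive~\cite{Gav19}.
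\end{itemize}

\end{document}
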